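# The Fractal Weyl Exponent of Open Quantum Cat Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\kappa$ be a hyperbolic automorphism of the two-torus with expansion $\lambda>1$, and let $\chi$ be a smooth cutoff equal to $1$ on its trapped set, of dimension $2\delta$. The fractal Weyl conjecture predicts that the associated $N\times N$ open quantum map has about $N^\delta$ eigenvalues outside a small disc. We show that the exponent $\delta$ is attained for every such pair $(\kappa,\chi)$. Along a sequence of values of $N$, each annulus around the circle of radius $\lambda^{-(1-\delta)/2}$ contains $N^{\delta+o(1)}$ eigenvalues. A lower bound in terms of pressure is proved for general smooth cutoffs, including dampings. The proof uses (a) a dual pair of digit systems whose exponential matrix is almost Hadamard, and (b) a lattice condition under which all periodic orbits enter a trace with the same phase.

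## 1. Introduction

This paper applies the Hadamard-matrix method of Jorgensen and Pedersen [JP] to a counting problem in quantum chaos. Let $\kappa\in SL_2(\mathbb Z)$ have spectral radius $\lambda>1$, let $U$ be its quantization on $\mathbb C^N$, and let $\chi$ be a smooth function on the torus with $0\le\chi\le1$. The *open quantum cat map* is $M_N=U\operatorname{Op}_N(\chi)$. Its *trapped set* $\mathcal K$ consists of the points whose orbit stays in $\operatorname{supp}\chi$, and we write $2\delta$ for its dimension. Let $\mathcal N_N(r)$ be the number of eigenvalues of modulus at least $r$, counted with algebraic multiplicity.

Upper bounds with the fractal exponent go back to Sjöstrand [Sj], and were proved for open quantum maps in [NSZ]. The *fractal Weyl conjecture* ([LSZ], [NZ]; see the survey [No]) says that they are sharp. It can be read in three ways:

(i) $\mathcal N_N(r)\sim C(r)N^\delta$, with $C(r)>0$ for small $r$;

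(ii) the exponent is optimal: $\limsup_N \log\mathcal N_N(r)/\log N=\delta$ for small $r$;

(iii) the exponent is already reached near the circle of radius $\lambda^{-(1-\delta)/2}$, which corresponds to half the classical escape rate.

Lower bounds are difficult because $M_N$ is far from normal. Nonnenmacher and Zworski [NZ] obtained the law for the Walsh model, where the Fourier transform is replaced by a tensor product and the spectrum can be computed. For the ordinary quantization of the baker's map, the lack of a matching lower bound is noted in [DJ]. The later papers [Li], [Cu], [So] improve upper bounds, for that map or for hyperbolic surfaces. We know of no published lower bound with the conjectured exponent for an open Anosov map.

We prove (ii) and (iii) for every $\kappa$ and every $\chi$ equal to $1$ on $\mathcal K$ (Theorem 6.3). No genericity or smallness assumption is made. For general $\chi$, the exponent lies between the values belonging to the sets trapped in $\{\chi=1\}$ and in $\operatorname{supp}\chi$ (Theorem 6.2). We do not prove (i), and our lower bounds hold along a sparse sequence of $N$.

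In [JP], two affine systems with digit sets $B$ and $L$ act in dual variables. A Hadamard condition on the matrix $(e^{2\pi ib\ell})$, together with a lattice condition, gives orthogonality at every level of the iteration. Here the two systems describe the unstable and stable directions of $\kappa$. Their matrix is generally not Hadamard. After a dilation it is *almost* Hadamard in the Schatten $4$-norm, and this property also survives iteration (Sections 3–4). It follows that a high moment of the eigenvalues is small (Section 5). A lattice condition on $N$ makes a lower moment large (Section 6). The two facts are compatible only if there are many eigenvalues.

## 2. Standing Assumptions

Write $e(t)=e^{2\pi it}$. After a linear change of variables of determinant one, the torus is $\mathbb T=\mathbb R^2/\Gamma$, where $\Gamma$ has covolume one, and
$$\kappa(x,y)=\pm(\lambda x,\lambda^{-1}y).$$
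The coordinates of a point $z$ are $x(z),y(z)$, and $F$ is a half-open fundamental parallelogram. The lattice $\Gamma$ is self-dual for $\omega(z,z')=yx'-xy'$.

Throughout, $N$ is an *even* positive integer. On $L^2(\mathbb R)$ put $T(z)f(u)=e(Ny(u-x/2))f(u-x)$, so that
$$T(z)T(z')=e(N\omega(z,z')/2)\,T(z+z').\tag{2.1}$$
The state space $\mathcal H_N$ is the quotient of the Schwartz space by the null space of the nonnegative form
$$\langle[f],[g]\rangle=\sum_{l\in\Gamma}\langle T(l)f,g\rangle .\tag{2.2}$$
We use the following standard facts ([HB], [BoD], [FND]).

(a) $\dim\mathcal H_N=N$. For $m\in\Gamma$, the operator $T(m/N)$ induces a unitary $\tau(m)$, with $\tau(Nm)=1$. As $m$ runs over representatives of $\Gamma/N\Gamma$, the $\tau(m)$ form an orthogonal basis for the Hilbert–Schmidt inner product.

(b) The dilation $f\mapsto\lambda^{-1/2}f(\pm\,\cdot/\lambda)$ induces a unitary $U$ with $U\tau(m)U^{-1}=\tau(\kappa m)$.

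(c) For $f(z)=\sum_m\hat f(m)e(\omega(m,z))$ let $\operatorname{Op}_N(f)=\sum_m\hat f(m)\tau(m)$. Then $\|\operatorname{Op}_N(f)\|\le\sup|f|+o(1)$ as $N\to\infty$, uniformly on bounded subsets of $C^\infty(\mathbb T)$.

(d) If $g$ is a Schwartz function of norm one, then for $f\in L^2(\mathbb R)$ and $v\in\mathcal H_N$,
$$N\int_{\mathbb R^2}|\langle f,T(z)g\rangle|^2dz=\|f\|^2,\qquad N\int_F|\langle v,[T(z)g]\rangle|^2dz=\|v\|^2.\tag{2.3}$$

Fix $\chi\in C^\infty(\mathbb T;[0,1])$. Let $M=U\operatorname{Op}_N(\chi)$, with eigenvalues $\zeta_1,\dots,\zeta_N$, and set
$$\mathcal K=\bigcap_{j\in\mathbb Z}\kappa^j(\operatorname{supp}\chi),\qquad \delta=\frac{h_{\rm top}(\kappa|_{\mathcal K})}{\log\lambda}.$$
Define $\delta_1$ in the same way from the set $\{\chi=1\}$, with $\delta_1=-\infty$ if this set contains no orbit.

For a continuous function $a\ge0$ on $\mathbb T$ put
$$a^{(j)}=\prod_{i=0}^{j-1}a\circ\kappa^i,\qquad a^{(-j)}=a^{(j)}\circ\kappa^{-j},\qquad P(a)=\frac1{\log\lambda}\sup_\mu\Big(h(\mu)+\int\log a\,d\mu\Big).$$
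The supremum is over invariant probability measures. We assume $P(\chi)>-\infty$. The variational principle gives
$$\delta_1\le P(\chi^{s'})\le P(\chi^s)\le\delta\qquad(0<s\le s').\tag{2.4}$$

Suppose that $a$ is smooth and strictly positive. Summing two geometric series gives, for each fixed $C'$,
$$a^{(j)}(z)\le Ca^{(j)}(z')\quad\text{if}\quad \lambda^j|x-x'|+|y-y'|\le C'.\tag{2.5}$$
The same holds for $a^{(-j)}$ with $x$ and $y$ interchanged. Let $\operatorname{Fix}_j$ be the set of fixed points of $\kappa^j$ on $\mathbb T$. The Gibbs property of equilibrium states [Bow] gives
$$\lambda^j\int_{\mathbb T}a^{(j)}dz+\sum_{z\in\operatorname{Fix}_j}a^{(j)}(z)\le C\lambda^{jP(a)}\qquad(j\ge1).\tag{2.6}$$
Since $\chi$ may vanish, we also need the following lemma. Its second part uses Katok's closing argument [Ka].

**Lemma 2.1.** *For $s>0$ we have $P((\chi+\eta)^s)\downarrow P(\chi^s)$ as $\eta\downarrow0$. For every $\alpha>0$ there are infinitely many $k$ with*
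$$\sum_{z\in\operatorname{Fix}_{2k}}\chi^{(2k)}(z)\ge2\lambda^{k(2P(\chi)-\alpha)}.\tag{2.7}$$

*Proof.* Entropy is upper semicontinuous, since $\kappa$ is expansive. For a decreasing family of upper semicontinuous functions on a compact space, the suprema converge to the supremum of the limit. This proves the first assertion.

For the second, the ergodic decomposition allows us to work with an ergodic $\mu$ that nearly attains $P(\chi)$. Fix $\varepsilon>0$. By Birkhoff's theorem, $\log\chi(\kappa^iz)=o(|i|)$ almost everywhere. Together with the Brin–Katok formula [BK], this yields constants $c,\varrho,j_0>0$ and a set $E$ with $\mu(E)>0$ such that, for $z\in E$, $i\in\mathbb Z$ and $j\ge j_0$,
$$\chi(\kappa^iz)\ge c\lambda^{-|i|/2},\qquad \chi^{(j)}(z)\ge e^{j(\int\log\chi\,d\mu-\varepsilon)},$$
$$\mu\{z':\operatorname{dist}(\kappa^iz,\kappa^iz')<\varrho\text{ for }0\le i<j\}\le e^{-j(h(\mu)-\varepsilon)}.$$
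We may take $\operatorname{diam}E$ as small as we like. Khintchine's recurrence theorem for $\kappa^2$ gives $\mu(E\cap\kappa^{-j}E)\ge\mu(E)^2/2$ for infinitely many even $j$.

By the Anosov closing lemma, each $z\in E\cap\kappa^{-j}E$ determines a point $z^*\in\operatorname{Fix}_j$ with
$$\operatorname{dist}(\kappa^iz,\kappa^iz^*)\le C(\operatorname{diam}E)\lambda^{-\min(i,j-i)}\qquad(0\le i\le j).$$
Now $\chi$ is Lipschitz and $\chi(\kappa^iz)\ge c\lambda^{-\min(i,j-i)/2}$. Hence $\chi^{(j)}(z^*)\ge\chi^{(j)}(z)/2$ when $\operatorname{diam}E$ is small. The points $z$ with a given $z^*$ lie in a set of measure at most $e^{-j(h(\mu)-\varepsilon)}$. So there are at least $\frac12\mu(E)^2e^{j(h(\mu)-\varepsilon)}$ points $z^*$, and (2.7) follows. ∎

## 3. Almost Hadamard Matrices

We write $\|H\|_4^4=\operatorname{tr}(H^*H)^2$, and identify an integral operator with its kernel. An $n\times n$ matrix with unimodular entries satisfies $\|H\|_4^4\ge n^3$. Equality holds exactly when $H^*H=nI$, which is the Hadamard condition of [JP]. We therefore use the $4$-norm to measure the failure of that condition.

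For bounded real functions $f,g$ and any kernel $H$, expanding the exponential gives
$$\|e(f(u)g(v))H(u,v)\|_4\le e^{2\pi\|f\|_\infty\|g\|_\infty}\|H\|_4.\tag{3.1}$$

Fix $C_0\ge\lambda$, and let $R=\lambda^q\ge2$ with $q$ an integer. Let $B,L\subset[-C_0R,C_0R]$ be finite sets with positive weights $p(b)$ and $p'(\ell)$. For strings $\mathbf b\in B^n$ and $\boldsymbol\ell\in L^n$ put
$$x_{\mathbf b}=\sum_{i=1}^nR^{-i}b_i,\qquad y_{\boldsymbol\ell}=\sum_{i=1}^nR^{-i}\ell_i .$$
These numbers lie in $[-2C_0,2C_0]$. The weight of a string is the product of the weights of its digits. For a real dilation parameter $t$, define
$$H_n(\mathbf b,\boldsymbol\ell)=\sqrt{p(\mathbf b)p'(\boldsymbol\ell)}\;e(tR^nx_{\mathbf b}y_{\boldsymbol\ell}).\tag{3.2}$$

**Lemma 3.1.** *For $1\le t\le\lambda$ we have $\|H_n\|_4\le(C_1\|H_1\|_4)^n$, where $C_1=\exp(4\pi\lambda C_0^2)$.*

*Proof.* Write strings of length $n+1$ as $(b,\mathbf b)$ and $(\boldsymbol\ell,\ell)$. Then
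$$R^{n+1}x_{(b,\mathbf b)}y_{(\boldsymbol\ell,\ell)}=R^nby_{\boldsymbol\ell}+b\ell/R+R^nx_{\mathbf b}y_{\boldsymbol\ell}+x_{\mathbf b}\ell/R .$$
By (3.1), the last term can be removed at the cost of the factor $C_1$. The remaining matrix is
$$G\big((b,\mathbf b),(\boldsymbol\ell,\ell)\big)=e(tR^nby_{\boldsymbol\ell})\,H_1(b,\ell)\,H_n(\mathbf b,\boldsymbol\ell).$$
In $\operatorname{tr}(G^*G)^2$ we sum first over the two copies of $\ell$ and of $\mathbf b$. This gives
$$\|G\|_4^4=\sum_{b,b',\boldsymbol\ell,\boldsymbol\ell'}e\big(tR^n(b-b')(y_{\boldsymbol\ell}-y_{\boldsymbol\ell'})\big)\,|H_1H_1^*(b,b')|^2\,|H_n^*H_n(\boldsymbol\ell,\boldsymbol\ell')|^2 .$$
The right side is at most $\|H_1\|_4^4\|H_n\|_4^4$, and the lemma follows by induction. ∎

**Lemma 3.2.** *Suppose that, for some real $P_1,P_2$,*
$$\sum_{|b-b'|\le2C_0\lambda^j}p(b)p(b')\le C_2\lambda^{2jP_1+(q-j)P_2}\qquad(0\le j\le q),\tag{3.3}$$
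*and that the same holds for $(L,p')$. Then there is a nonempty open interval $O\subset(1,\lambda)$ such that*
$$\|H_1\|_4^4\le C_3\,q\,R^{2P_1+P_2}\qquad(t\in O).$$
*Here $C_3$ depends only on $C_2$ and $\lambda$.*

*Proof.* Choose an integrable $\phi\ge0$ with $\phi\ge1$ on $[1,\lambda]$ and with Fourier transform supported in $[-1,1]$. Since
$$\|H_1\|_4^4=\sum p(b)p(b')p'(\ell)p'(\ell')\,e\big(t(b-b')(\ell-\ell')/R\big),$$
integration against $\phi$ gives
$$\int_1^\lambda\|H_1\|_4^4\,dt\le C\sum_{|b-b'||\ell-\ell'|\le R}p(b)p(b')p'(\ell)p'(\ell').$$
For a term of this sum, let $j\ge0$ be least with $|b-b'|\le2C_0\lambda^j$. Then $j\le q$ and $|\ell-\ell'|\le2C_0\lambda^{q-j}$. By (3.3), each $j$ contributes at most $C_2^2R^{2P_1+P_2}$. The conclusion follows because $\|H_1\|_4$ is continuous in $t$. ∎

## 4. Dual Digit Systems

Fix a smooth $a>0$ on $\mathbb T$. For $z\in F$ and $j\ge0$ write
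$$\kappa^jz=l_j(z)+z_j,\qquad l_j(z)\in\Gamma,\quad z_j\in F.$$
Let $\Gamma_j=l_j(F)$, and give $l\in\Gamma_j$ the weight $p_j(l)=\sup\{a^{(j)}(z):l_j(z)=l\}$. For $l\in\Gamma_j$ we have $|x(l)|\le C_0\lambda^j$ and $|y(l)|\le C_0$, with $C_0$ independent of $j$. In particular, a unit interval contains a bounded number of the points $x(l)$. We enlarge $C_0$ so that $C_0\ge\lambda$ and $F\subset[-C_0,C_0]^2$.

For even $q$ put $R=\lambda^q$ and $B=x(\Gamma_q)$, with the weights $p_q$. (The coordinate $x$ is injective on $\Gamma$.) The *dual system* $(L,p')$ is obtained in the same way from $\kappa^{-1}$, the function $a\circ\kappa^{-1}$, and the coordinate $y$.

**Lemma 4.1.** *Both systems satisfy (3.3) with $P_1=P(a)$, $P_2=P(a^2)$, and $C_2$ independent of $q$.*

*Proof.* It suffices to treat $B$. For each $l\in\Gamma_j$ choose $z$ with $l_j(z)=l$, and consider the box $z+[-\lambda^{-j},\lambda^{-j}]\times[-1,1]$. These boxes lie in a fixed bounded set and have bounded overlap. By (2.5), $a^{(j)}$ is comparable to $p_j(l)$ on the box. Thus (2.6) gives
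$$\sum_{l\in\Gamma_j}p_j(l)^s\le C\lambda^{jP(a^s)}\qquad(s=1,2).\tag{4.1}$$
Next, $l_{i+j}(z)=\kappa^jl_i(z)+l_j(z_i)$ and $a^{(i+j)}(z)=a^{(i)}(z)a^{(j)}(z_i)$. Therefore
$$p_q(l)\le\sum_{\kappa^jl'+l''=l}p_{q-j}(l')p_j(l'').$$
If two values of $x(l)$ differ by at most $2C_0\lambda^j$, the corresponding values of $x(l')$ differ by at most a constant. The left side of (3.3) is therefore at most
$$C\Big(\sum_{l''}p_j(l'')\Big)^2\sum_{l'}p_{q-j}(l')^2,$$
and (4.1) applies. ∎

Let $I=[-C_0-1,C_0+1]$, and define a kernel on $I\times I$ by
$$S_j(x,y)=N^{1/2}\,a^{(j)}(x,0)^{1/2}\,e(Nxy)\,a^{(-j)}(0,y)^{1/2}.\tag{4.2}$$

**Lemma 4.2.** *For every $\alpha>0$ there are an even $q$, a nonempty open interval $O\subset(1,\lambda)$, and a constant $C$ such that*
$$\|S_{nq}\|_4^4\le CN^{2P(a)+P(a^2)-2+\alpha}\qquad\text{whenever } n\ge1\text{ and } N\lambda^{-nq}\in O.$$

*Proof.* Choose $q$ so large that $C_1^4C_3q\le R^\alpha$. Take $O$ from Lemma 3.2, and put $t=NR^{-n}$. By Lemmas 3.1 and 4.1,
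$$\|H_n\|_4^4\le R^{n(2P(a)+P(a^2)+\alpha)}.\tag{4.3}$$

Divide $I$ into finitely many pieces, on each of which $z=(x,0)-l_0\in F$ for a fixed $l_0\in\Gamma$. With $b_i=x(l_q(z_{(i-1)q}))$ we have
$$x=x(l_0)+x_{\mathbf b}+R^{-n}\xi,\qquad|\xi|\le C_0,\qquad a^{(nq)}(x,0)\le p(\mathbf b).$$
On each piece, $x\mapsto(\mathbf b,\xi)$ is injective and carries $dx$ to $R^{-n}d\xi$. Treat $y$ in the same way.

On a product of pieces, $S_{nq}$ is now obtained from the kernel
$$N^{1/2}R^{-n}\sqrt{p(\mathbf b)p'(\boldsymbol\ell)}\;e\big(tR^n(x_{\mathbf b}+R^{-n}\xi)(y_{\boldsymbol\ell}+R^{-n}\xi')\big)$$
by multiplying on either side by functions of modulus at most one. The phase differs from that of $H_n$ by $t\xi y_{\boldsymbol\ell}+t(x_{\mathbf b}+R^{-n}\xi)\xi'$. Two applications of (3.1) give $\|S_{nq}\|_4\le CN^{-1/2}\|H_n\|_4$. Now use (4.3). ∎

## 5. Moments of the Eigenvalues

Fix $\eta,\varepsilon\in(0,1)$ and take $a=\chi+\eta$. In this section $k$ is large and
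$$\lambda^{(1+\varepsilon)k}\le N\le\lambda^{3k}.\tag{5.1}$$
Thus $k$ is comparable to $\log N$, and $\rho:=(\lambda^k/N)^{1/2}\le N^{-\varepsilon/6}$. We write $O(N^{-\infty})$ for a quantity that is $O(N^{-A})$ for every $A$, uniformly in the points and indices involved. The functions $a^{(\pm k)}$ lie between two fixed powers of $N$, so such errors may be multiplied or divided by them.

For $0\le j\le k$ put $\sigma_j=\lambda^{k-2j}$ and
$$g_j(u)=(2N\sigma_j)^{1/4}e^{-\pi N\sigma_ju^2},\qquad\psi^j_z=[T(z)g_j],\qquad|z|_j^2=N(\sigma_jx^2+y^2/\sigma_j).$$
Then $U\psi_z^j=\psi^{j+1}_{\kappa z}$, and $\tau(m)\psi_z^j$ is a unimodular multiple of $\psi^j_{z+m/N}$. Moreover,
$$|\kappa z|_{j+1}=|z|_j,\qquad|z|\le\rho|z|_j,\qquad|m/N|_j\le\rho|m|.\tag{5.2}$$
Gaussian integration gives
$$\langle T(z)g_j,g_j\rangle=e^{-\pi|z|_j^2/2},\qquad|\langle T(z)g_k,g_0\rangle|\le e^{-\pi|z|^2/(2\rho^2)}.\tag{5.3}$$
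In particular, $\|\psi_z^j\|=1+O(N^{-\infty})$ by (2.2).

**Lemma 5.1.** *Uniformly in $z,z'$:*

(i) $\|M^k\psi_z^0\|\le Ca^{(k)}(z)$;

(ii) *$\langle M^k\psi^0_z,\psi^k_{z'}\rangle=O(N^{-\infty})$ unless $|\kappa^kz-z'+l|_k\le2k$ for some $l\in\Gamma$.*

*Proof.* Truncating the Fourier series of $\chi$ to $|m|\le1/\rho$ changes $M^j$, for $j\le k$, by $O(N^{-\infty})$. Hence (5.2) gives
$$M^j\psi_z^0=\sum_ic_i\psi^j_{w_i}+O(N^{-\infty}),\qquad\sum_i|c_i|\le N^C,\qquad|w_i-\kappa^jz|_j\le j.\tag{5.4}$$
Part (ii) follows from (5.4), (2.2) and (5.3), since $e^{-\pi k^2/4}=O(N^{-\infty})$.

We next claim that, uniformly for $f$ in a bounded subset of $C^\infty(\mathbb T)$,
$$\operatorname{Op}_N(f)\psi_w^j=O(N^{-\infty})\quad\text{if $f$ vanishes near $w$}.\tag{5.5}$$
Up to $O(N^{-\infty})$, this vector is the class of
$$T(w)\sum_{|m|\le1/\rho}\hat f(m)e(\omega(m,w))\,T(m/N)g_j .\tag{5.6}$$
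By (5.2) and (5.3), the terms $l\ne0$ in (2.2) contribute $O(N^{-\infty})$ to its squared norm. So we may estimate (5.6) in $L^2(\mathbb R)$, and there restore the full sum over $m$.

Write $T(m/N)=e^{iX_m}$, where $X_m$ is selfadjoint and linear in $m$. By (5.3), $X_m$ has a centered Gaussian distribution of variance $\pi|m/N|_j^2$ in the state $g_j$. Hence, for every $\nu$, the vector $T(m/N)g_j$ is a polynomial in $m$ of degree less than $\nu$, plus an error of norm $O((\rho|m|)^\nu)$. The polynomial contributes zero, because all derivatives of $f$ vanish at $w$. The error contributes $O(\rho^\nu)$. This proves (5.5).

Finally, choose a smooth $\vartheta:\mathbb T\to[0,1]$, equal to $1$ near $0$, with support so small that $\sup\big(\chi\,\vartheta(\cdot-w)\big)\le\chi(w)+\eta/2$ for all $w$. The points $w_i$ in (5.4) lie within $k\rho=o(1)$ of $\kappa^jz$. By (5.5), we may replace $\chi$ by $\chi\,\vartheta(\cdot-\kappa^jz)$ when acting on $M^j\psi^0_z$. Property (c) of Section 2 then gives
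$$\|M^{j+1}\psi_z^0\|\le a(\kappa^jz)\|M^j\psi_z^0\|+O(N^{-\infty}).$$
Iteration proves (i). ∎

We shall use Weyl's inequality: for every $s>0$, the sum of the $s$-th powers of the moduli of the eigenvalues is at most the corresponding sum for the singular values.

**Lemma 5.2.** *Under (5.1), for $0<s\le2$,*
$$\sum_i|\zeta_i|^{sk}\le CN\lambda^{k(P(a^s)-1)},\tag{5.7}$$
$$\sum_i|\zeta_i|^{4k}\le Ck^8\|S_k\|_4^4+O(N^{-\infty}).\tag{5.8}$$

*Proof.* By (2.3) and Jensen's inequality for the spectral measure of $|M^k|^2$,
$$\operatorname{tr}|M^k|^s=N\int_F\langle|M^k|^s\psi_z^0,\psi_z^0\rangle\,dz\le CN\int_F\|M^k\psi_z^0\|^sdz.$$
Lemma 5.1(i), (2.6) and Weyl's inequality give (5.7).

For (5.8), let $J_j:\mathcal H_N\to L^2(F)$ be the isometry $J_jv(z)=N^{1/2}\langle v,\psi^j_z\rangle$. Let $W$ and $W'$ denote multiplication by $a^{(k)}$ and $a^{(-k)}$ on $L^2(F)$. Define $A$ by
$$J_kM^kJ_0^*=W'^{1/2}AW^{1/2}.$$
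The left side has kernel $N\langle M^k\psi_z^0,\psi^k_{z'}\rangle$. The exceptional set in Lemma 5.1(ii) has sections of area at most $4\pi k^2/N$ in either variable. On that set, the orbits of $z$ and $\kappa^{-k}z'$ on $\mathbb T$ stay within $2k\rho$ of each other for $k$ steps. Since $k^2\rho\to0$, the numbers $W(z)$ and $W'(z')$ are comparable there. By Lemma 5.1, the kernel of $A$ is thus $O(N)$ on that set and $O(N^{-\infty})$ elsewhere. Schur's test gives $\|A\|\le Ck^2$.

Now $M^k=J_k^*W'^{1/2}AW^{1/2}J_0$ has the same nonzero eigenvalues, with multiplicity, as $AZ$, where
$$Z=W^{1/2}J_0J_k^*W'^{1/2}.$$
By Weyl's inequality, it remains to show that
$$\|Z\|_4\le C\|S_k\|_4+O(N^{-\infty}).\tag{5.9}$$

Define $V_j:L^2(\mathbb R)\to L^2(F)$ by $V_jf(z)=N^{1/2}\langle f,T(z)g_j\rangle$. This is a contraction by (2.3). By (2.2) and (5.3),
$$J_0J_k^*=\sum_{|l|\le\operatorname{diam}F+1}V_0T(l)V_k^*+O(N^{-\infty}).\tag{5.10}$$
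Here and below the errors are in Hilbert–Schmidt norm.

The function $T(z)g_0$ has norm $O(N^{-\infty})$ outside $|u-x(z)|\le\lambda^{-k}$. Cut the line into intervals of length $\lambda^{-k}$, and cut $F$ into the corresponding vertical strips. Then $V_0$ is block tridiagonal up to $O(N^{-\infty})$. On each of these blocks, $W(z)$ and $v(u):=a^{(k)}(u,0)1_I(u)$ are comparable to one constant, by (2.5). Hence
$$W^{1/2}V_0=G_0\,v^{1/2}+O(N^{-\infty}),\qquad\|G_0\|\le C.$$
Let $\mathcal F$ be the unitary with kernel $N^{1/2}e(-Nyu)$. The function $\mathcal FT(z)g_k$ is concentrated in the same way near $y(z)$. With $v'(y)=a^{(-k)}(0,y)1_I(y)$, we get
$$W'^{1/2}V_k=G_k\,v'^{1/2}\mathcal F+O(N^{-\infty}),\qquad\|G_k\|\le C.$$
The kernel of $v^{1/2}T(l)\mathcal F^*v'^{1/2}$ is $S_k$, multiplied by unimodular functions of the two variables separately. Substitution in (5.10) proves (5.9). ∎

## 6. The Weyl Exponent

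We now impose the lattice condition. By the Cayley–Hamilton theorem,
$$\kappa^k-\kappa^{-k}=u_k(\kappa-\kappa^{-1}),\qquad(\kappa-\kappa^{-1})^2=(\operatorname{tr}\kappa)^2-4,$$
where $u_k$ is an integer of modulus $(\lambda^k-\lambda^{-k})/(\lambda-\lambda^{-1})$. Put $D_k=((\operatorname{tr}\kappa)^2-4)|u_k|$. Then
$$D_k(\kappa^{2k}-1)^{-1}\Gamma\subset\Gamma,\qquad D_k\le C\lambda^k.\tag{6.1}$$
So the points of period $2k$ have a common denominator of size $\lambda^k$, although their number is $n_k=\lambda^{2k}+\lambda^{-2k}-2$. This arithmetic also underlies the short quantum periods of [BnD] and [FND]. The next lemma is a weighted form of Keating's trace formula [Ke]; compare also [Fa].

**Lemma 6.1.** *Assume (5.1), and suppose that $4D_k$ divides $N$. Then*
$$n_k^{1/2}\,|\operatorname{tr}M^{2k}|=\sum_{z\in\operatorname{Fix}_{2k}}\chi^{(2k)}(z)+O\big(N^{-1/2}\lambda^{2kP(a)}\big).\tag{6.2}$$

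*Proof.* Put $\gamma=\kappa^{2k}$ and $c=(\lambda^{2k}+1)/(\lambda^{2k}-1)$. For $m\in\Gamma$ define
$$Q(m)=\tfrac14\omega\big(m,(\gamma+1)(\gamma-1)^{-1}m\big)=\tfrac c2\,x(m)y(m),$$
$$f(m)=e(Q(m)/N)\operatorname{tr}(U^{2k}\tau(m)).$$
For $l\in\Gamma$, conjugation by $\tau(\gamma l)$ gives
$$\operatorname{tr}(U^{2k}\tau(m))=\operatorname{tr}\big(U^{2k}\tau(-l)\tau(m)\tau(\gamma l)\big).$$
We also have
$$Q(m+(\gamma-1)l)-Q(m)=\tfrac12\big(\omega(m,(\gamma+1)l)-\omega(l,\gamma l)\big).$$
With (2.1), these identities show that $f$ is periodic under $\Gamma'=(\gamma-1)\Gamma$.

By (6.1), $N\Gamma\subset\Gamma'$ and $NQ(l)\in\mathbb Z$. Since $\tau(m+Nl)=e(-\omega(m,l)/2)\tau(m)$, it follows that
$$f(m)=f(m+Nl)=e\big(\omega(m,(\gamma-1)^{-1}l)\big)f(m).$$
The annihilator of $\operatorname{Fix}_{2k}=(\gamma-1)^{-1}\Gamma/\Gamma$ is $\Gamma'$. Hence $f=f(0)1_{\Gamma'}$. Parseval's identity for the basis $\tau(m)$ gives $\sum_{\Gamma/N\Gamma}|f|^2=N^2$, so $|f(0)|^2=n_k$. Thus, for a constant $\theta$ of modulus one,
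$$\operatorname{tr}(U^{2k}\tau(m))=\theta n_k^{-1/2}e(-Q(m)/N)\sum_{z\in\operatorname{Fix}_{2k}}e(\omega(m,z)).\tag{6.3}$$

Now $M^{2k}=U^{2k}\chi_{2k-1}\cdots\chi_0$, where $\chi_j=\sum_m\hat\chi(m)\tau(\kappa^{-j}m)$. By (2.1) and (6.3),
$$\operatorname{tr}M^{2k}=\theta n_k^{-1/2}\sum_{z\in\operatorname{Fix}_{2k}}\ \sum_{m_0,\dots,m_{2k-1}}e(\Phi/N)\prod_j\hat\chi(m_j)e(\omega(m_j,\kappa^jz)),\tag{6.4}$$
where
$$\Phi=\tfrac12\sum_{i,j}\big(\operatorname{sgn}(i-j)-c\big)\,y(\kappa^{-i}m_i)\,x(\kappa^{-j}m_j).$$
The coefficient of $y(m_i)x(m_j)$ has modulus $\frac12\lambda^{i-j}|\operatorname{sgn}(i-j)-c|$. This is bounded uniformly in $i,j,k$, because $c-1=2/(\lambda^{2k}-1)$.

Expand $e(\Phi/N)$ by Taylor's formula, with remainder of order $\nu$. The constant term contributes $\chi^{(2k)}(z)$ to the inner sum in (6.4). A term of order $n$, with $1\le n<\nu$, gives $O(k^{2n})$ products in which at most $2n$ of the factors $\chi(\kappa^jz)$ are differentiated. Since $a\ge\max(\chi,\eta)$, its contribution is $O((k^2/N)^na^{(2k)}(z))$. The remainder is at most
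$$C_\nu(k^2/N)^\nu(1+\|\hat\chi\|_{\ell^1})^{2k}.$$
For a large fixed $\nu$, this is $O(N^{-1}\eta^{2k})$. The inner sum is therefore $\chi^{(2k)}(z)+O(N^{-1/2}a^{(2k)}(z))$, and (2.6) completes the proof. ∎

**Theorem 6.2.** *Let $\kappa\in SL_2(\mathbb Z)$ be hyperbolic, and let $\chi\in C^\infty(\mathbb T;[0,1])$ satisfy $P(\chi)>-\infty$. If $0<r<\lambda^{P(\chi)-(1+\delta)/2}$, then*
$$\delta_1\ \le\ 2P(\chi)-P(\chi^2)\ \le\ \limsup_{N\to\infty}\frac{\log\mathcal N_N(r)}{\log N}\ \le\ \delta.\tag{6.5}$$

*Proof.* Write $P=P(\chi)$ and $d=2P-P(\chi^2)$. The first inequality follows from (2.4).

Let $0<\alpha<1/4$ and $0<s<2$. We choose the remaining parameters in the following order. By Lemma 2.1, fix $\eta$ so that $a=\chi+\eta$ satisfies
$$P(a^u)\le P(\chi^u)+\alpha/10\qquad(u=s,1,2).$$
Put $E=2P(a)+P(a^2)-2+\alpha/10$, and fix $\varepsilon>0$ with
$$\varepsilon\big(1+|E|+4\log_\lambda(1/\eta)\big)\le\alpha/2 .$$
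Finally, take $q$ and $O$ from Lemma 4.2, with $\alpha/10$ in place of $\alpha$.

For large $k$ and any $N$ with
$$\lambda^{(1+\varepsilon)k}\le N\le\lambda^{(1+\varepsilon)k+q+2},\tag{6.6}$$
inequalities (5.7) and (2.4) give
$$\sum_i|\zeta_i|^{sk}\le\lambda^{k(\delta+\alpha)}.\tag{6.7}$$
Every large $N$ satisfies (6.6) for some $k$, and then $\mathcal N_N(r)\le r^{-sk}\lambda^{k(\delta+\alpha)}$. Letting $s$ and $\alpha$ tend to zero proves the upper bound in (6.5).

For the lower bound, take a large $k$ satisfying (2.7). Let $k'$ be the least multiple of $q$ with $k'\ge(1+\varepsilon)k$. By (6.1), the interval $\lambda^{k'}O$ is much longer than $4D_k$. So it contains a multiple $N$ of $4D_k$, and this $N$ satisfies (6.6).

The error in (6.2) is $O(\lambda^{k(2P+\alpha/5-1/2)})$, which is negligible compared with (2.7). Since $n_k\le\lambda^{2k}$,
$$\Big|\sum_i\zeta_i^{2k}\Big|\ge\lambda^{k(2P-1-\alpha)}.\tag{6.8}$$
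Since $a\ge\eta$, we have $\|S_k\|_4\le\eta^{-(k'-k)}\|S_{k'}\|_4$. Hence (5.8) and Lemma 4.2 give
$$\sum_i|\zeta_i|^{4k}\le Ck^8\eta^{-4\varepsilon k}N^E\le\lambda^{k(2P+P(\chi^2)-2+\alpha)}.\tag{6.9}$$

Write $r=\lambda^{P-(1+\delta)/2-\beta}$ with $\beta>0$. We may suppose that $s$ and $\alpha$ were chosen with $r^{-s}\le\lambda^\beta$ and $\alpha<\beta/2$. By (6.7),
$$\sum_{|\zeta_i|<r}|\zeta_i|^{2k}\le r^{(2-s)k}\lambda^{k(\delta+\alpha)}\le\lambda^{k(2P-1-\beta+\alpha)}.$$
For large $k$, this is at most half the right side of (6.8). The Cauchy–Schwarz inequality now gives
$$\tfrac14\lambda^{2k(2P-1-\alpha)}\le\Big(\sum_{|\zeta_i|\ge r}|\zeta_i|^{2k}\Big)^2\le\mathcal N_N(r)\sum_i|\zeta_i|^{4k}.$$
With (6.9), we obtain
$$\mathcal N_N(r)\ge\tfrac14\lambda^{k(d-3\alpha)}.\tag{6.10}$$
This holds for infinitely many $k$. Since $\varepsilon\le\alpha$ and $\alpha$ is arbitrarily small, (6.6) and (6.10) finish the proof. ∎

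**Theorem 6.3.** *Let $\kappa\in SL_2(\mathbb Z)$ be hyperbolic. Suppose that $\chi\in C^\infty(\mathbb T;[0,1])$ equals $1$ on its nonempty trapped set $\mathcal K$, and put $r_0=\lambda^{-(1-\delta)/2}$. Then*
$$\limsup_{N\to\infty}\frac{\log\mathcal N_N(r)}{\log N}=\delta\qquad(0<r<r_0).\tag{6.11}$$
*Moreover, there is one sequence $N\to\infty$ along which, for all $0<r_1<r_0<r_2$,*
$$\#\{i:r_1\le|\zeta_i|\le r_2\}=N^{\delta+o(1)}.\tag{6.12}$$

*Proof.* Here $\delta_1=\delta$, so $P(\chi)=P(\chi^2)=\delta$. Thus (6.11) is a case of Theorem 6.2.

Take $r=r_0\lambda^{-\beta}$ in the preceding proof. For the values of $N$ constructed there, (6.9) gives
$$\mathcal N_N(r_0\lambda^\beta)\le\lambda^{k(\delta+\alpha-4\beta)}.$$
This is negligible compared with (6.10), as $\alpha<\beta/2$. So the annulus $r_0\lambda^{-\beta}\le|\zeta|\le r_0\lambda^\beta$ contains at least $\frac18\lambda^{k(\delta-3\alpha)}$ eigenvalues. Choose one such $N$ for each $\beta=1,\frac12,\frac13,\dots$, with $N$ increasing to infinity. This gives the lower bound in (6.12), and (6.11) gives the upper bound. ∎

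## 7. Examples

### 7.1 Horseshoes

Let $\mathcal K$ be any nonempty locally maximal compact invariant set of $\kappa$. Choose $\chi$ equal to $1$ on $\mathcal K$ and supported in an isolating neighborhood. Then $\mathcal K$ is the trapped set, and Theorem 6.3 applies. The horseshoes of [Ka], together with their subshifts of finite type, give a dense set of values of $\delta$ in $(0,1)$ for each $\kappa$.

For $\kappa=\begin{pmatrix}2&1\\1&1\end{pmatrix}$, the integer $u_k$ is the Fibonacci number $F_{2k}$. The values of $N$ in (6.12) are then multiples of $20F_{2k}$, of size $F_{2k}^{1+o(1)}$.

### 7.2 Round Holes

Let $\delta(t)$ be the entropy, divided by $\log\lambda$, of the set of orbits avoiding an open disc of radius $t$ with a fixed center. We consider radii for which this set is nonempty. Suppose that $\chi=0$ in the disc of radius $t_1$, and $\chi=1$ outside the disc of radius $t_2>t_1$. For small $r$, Theorem 6.2 places the Weyl exponent in $[\delta(t_2),\delta(t_1)]$, whatever the profile of $\chi$.

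The function $\delta(t)$ is monotone. So, for all but countably many $t$, this interval shrinks to $\delta(t)$ as $t_1,t_2\to t$. No Markov property of the hole is needed.

### 7.3 Damped Maps

Let $\chi>0$ everywhere, so that $\delta=1$. Schenck [Sc] showed that all but $o(N)$ eigenvalues approach the circle of radius $\bar r=\exp\int\log\chi\,dz$. He also gave upper bounds for the number outside a larger circle; see [An] for damped waves.

Suppose that $\log\chi$ is not cohomologous to a constant. Then Lebesgue measure is not its equilibrium state [Bow], and so $\lambda^{P(\chi)-1}>\bar r$. If $\mu$ is the equilibrium state of $2\log\chi$, then
$$2P(\chi)-P(\chi^2)\ge h(\mu)/\log\lambda>0.$$
For $\bar r<r<\lambda^{P(\chi)-1}$, Theorem 6.2 therefore shows that the number of exceptional eigenvalues with $|\zeta|\ge r$ is at least a positive power of $N$, for infinitely many $N$.

## 8. Concluding Remarks

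Several ingredients have earlier forms. The iteration of exact Hadamard matrices comes from [JP] and was developed in [St]. Lemma 3.1 is a Schatten-norm counterpart of the submultiplicative inequality in [DJ]. The effect of a generic dilation on the fractal uncertainty principle is raised in [Dy], and fourth moments are used for Weyl upper bounds in [Cu]. The deduction of eigenvalues from a large trace appears in [GZ], [JN] and [An].

The full exponent results from imposing two conditions on the same $N$. The almost Hadamard estimate requires only that $\log_\lambda N$ lie in an open set modulo $q$. The trace estimate requires only divisibility by $4D_k$. A factor $\lambda^{\varepsilon k}$ leaves enough room for both.

The second condition depends on the arithmetic of a linear automorphism. Our argument therefore does not decide the conjecture for nonlinear Anosov maps, baker's maps, or hyperbolic surfaces. For cat maps, it leaves open the lower bound for all large $N$, and the removal of the factor $N^{o(1)}$ in (6.12).

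## References

[An] N. Anantharaman, *Spectral deviations for the damped wave equation*, Geom. Funct. Anal. 20 (2010).

[BK] M. Brin and A. Katok, *On local entropy*, in Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983.

[BnD] F. Bonechi and S. De Bièvre, *Exponential mixing and $|\ln\hbar|$ time scales in quantized hyperbolic maps on the torus*, Comm. Math. Phys. 211 (2000).

[BoD] A. Bouzouina and S. De Bièvre, *Equipartition of the eigenfunctions of quantized ergodic maps on the torus*, Comm. Math. Phys. 178 (1996).

[Bow] R. Bowen, *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*, Lecture Notes in Math. 470, Springer, 1975.

[Cu] T. Cunningham, *Improved fractal Weyl bounds matching improved spectral gaps for hyperbolic surfaces and open quantum maps*, arXiv:2602.20392.

[DJ] S. Dyatlov and L. Jin, *Resonances for open quantum maps and a fractal uncertainty principle*, Comm. Math. Phys. 354 (2017).

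[Dy] S. Dyatlov, *An introduction to fractal uncertainty principle*, J. Math. Phys. 60 (2019).

[Fa] F. Faure, *Semi-classical formula beyond the Ehrenfest time in quantum chaos. (I) Trace formula*, Ann. Inst. Fourier 57 (2007).

[FND] F. Faure, S. Nonnenmacher and S. De Bièvre, *Scarred eigenstates for quantum cat maps of minimal periods*, Comm. Math. Phys. 239 (2003).

[GZ] L. Guillopé and M. Zworski, *The wave trace for Riemann surfaces*, Geom. Funct. Anal. 9 (1999).

[HB] J. H. Hannay and M. V. Berry, *Quantization of linear maps on a torus: Fresnel diffraction by a periodic grating*, Physica D 1 (1980).

[JN] D. Jakobson and F. Naud, *Lower bounds for resonances of infinite-area Riemann surfaces*, Anal. PDE 3 (2010).

[JP] P. E. T. Jorgensen and S. Pedersen, *Harmonic analysis of fractal measures*, Constr. Approx. 12 (1996).

[Ka] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980); see also the supplement by A. Katok and L. Mendoza in A. Katok and B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge, 1995.

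[Ke] J. P. Keating, *The cat maps: quantum mechanics and classical motion*, Nonlinearity 4 (1991).

[Li] Z. Li, *Weyl laws for open quantum maps*, J. Spectr. Theory 12 (2022).

[LSZ] W. T. Lu, S. Sridhar and M. Zworski, *Fractal Weyl laws for chaotic open systems*, Phys. Rev. Lett. 91 (2003).

[No] S. Nonnenmacher, *Spectral problems in open quantum chaos*, Nonlinearity 24 (2011).

[NSZ] S. Nonnenmacher, J. Sjöstrand and M. Zworski, *Fractal Weyl law for open quantum chaotic maps*, Ann. of Math. 179 (2014).

[NZ] S. Nonnenmacher and M. Zworski, *Distribution of resonances for open quantum maps*, Comm. Math. Phys. 269 (2007).

[Sc] E. Schenck, *Weyl laws for partially open quantum maps*, Ann. Henri Poincaré 10 (2009).

[Sj] J. Sjöstrand, *Geometric bounds on the density of resonances for semiclassical problems*, Duke Math. J. 60 (1990).

[So] L. Soares, *Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay*, arXiv:2610.17276.

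[St] R. S. Strichartz, *Mock Fourier series and transforms associated with certain Cantor measures*, J. Anal. Math. 81 (2000).
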